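# Exact phase boundary of the anisotropic Kondo model proposed for alkaline-earth atoms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Periodically driven alkaline-earth atoms have been proposed as a realization of the Kondo model with tunable anisotropy. The central prediction is that a ferromagnetic impurity is screened once its exchange is of easy-plane type. It has so far rested on weak-coupling scaling, continuum models and numerics. We prove it at every coupling strength for an impurity on a half-filled tight-binding chain. For $|J_z|<|J_\perp|$, the zero-temperature moment and the Curie constant vanish. For $J_z\le-|J_\perp|$, a nonzero moment survives. The transition therefore lies exactly on the isotropic ferromagnetic line, with no correction from the finite bandwidth or from strong coupling. The proof combines two positivity properties of the imaginary-time evolution with a Ward identity, and uses neither renormalization nor integrability.

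## I. Introduction

The fate of a spin in a Fermi sea is a basic non-perturbative problem of many-body physics. Scaling theory predicts that antiferromagnetic exchange screens the spin, while isotropic ferromagnetic exchange leaves it free [1–3]. Easy-plane ferromagnetic exchange is the most delicate case. The coupling first weakens, then changes character, and finally grows, so that screening can set in at arbitrarily low energy.

Ultracold atoms offer access to this regime. Spin exchange between localized and mobile ytterbium atoms has been observed [4], and tweezer implementations have been designed [5]. Kanász-Nagy *et al.* showed how a modulated Zeeman field tunes the anisotropy of ferromagnetic couplings, and predicted a transition into a screened phase [6]. They located it by second-order scaling and the numerical renormalization group.

The evidence for this transition remains of the same kind. The Bethe ansatz treats a continuum model with linear dispersion [7]. Variational and matrix-product-state calculations treat finite chains at selected couplings [8]. Rigorous work has determined the total spin of finite isotropic systems [9], solved a hierarchical model [10], and established transitions in the related spin-boson and inverse-square Ising models [11]. To our knowledge, none of it proves easy-plane screening for lattice fermions or locates their phase boundary.

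In this paper we do both, for the chain used in the quench calculations of Refs. [6, 8]. We build on the kink expansion of Anderson, Yuval and Hamann [2], Lieb's spin-reflection positivity [12], the Fortuin–Kasteleyn–Ginibre (FKG) inequality [13], and the Mermin–Wagner double commutator [14]. The main new step is to quantize the spins along an axis *inside* the easy plane. There are then two kinds of spin flip. The product of their amplitudes is tied to a positive density correlation, which prevents both from vanishing at low energy.

## II. Kondo model

### A. Formulation of the model

A spin-1/2 impurity $\mathbf S$ couples to the first site of a chain:

$$
H=-\sum_{l=1}^{L-1}\sum_{\alpha}t_l\,(c^\dagger_{l\alpha}c_{l+1,\alpha}+{\rm h.c.})
+J_\perp(S^xs^x_1+S^ys^y_1)+J_zS^zs^z_1-\mathbf h\cdot\mathbf S. \tag{1}
$$

Here $\mathbf s_l$ is the spin on site $l$, the hopping $t_1>0$ is arbitrary, and $t_l=1$ for $l\ge2$. The chemical potential is zero, and there is no potential scattering. An impurity at the center of a chain corresponds to $t_1=\sqrt2$, since the reflection-odd modes decouple.

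We assume $J_\perp\ne0$. A $\pi$ rotation of the impurity about $z$ then lets us take $J_\perp<0$.

At inverse temperature $\beta$ and $\mathbf h=0$, let $C^a(\tau)=\langle e^{\tau H}S^ae^{-\tau H}S^a\rangle$. This function decreases on $[0,\beta/2]$. The impurity susceptibility is $\chi^a=\int_0^\beta C^a(\tau)\,d\tau$.

### B. Phase diagram

**Theorem.**

*(a) Let $|J_z|<|J_\perp|$. Then $\langle\mathbf h\cdot\mathbf S\rangle/|\mathbf h|\to0$ as $L,\beta\to\infty$ and $\mathbf h\to0$, at any relative rates. At $\mathbf h=0$ and for $a=x,y,z$, we have $C^a(\tau)\to0$ as $\tau,L\to\infty$, uniformly in $\beta\ge2\tau$. In particular, the Curie constant $\chi^a/\beta$ tends to zero as $L,\beta\to\infty$.*

*(b) Let $J_z\le-|J_\perp|$. There is an $m_0>0$ such that, for all large odd $L$ and every field $\mathbf h=h\hat z$ with $h>0$, every ground state has $\langle S^z\rangle\ge m_0$.*

Together, the two parts determine the whole half-plane $J_z\le0$. They also give a simple rule for designing a drive. The exchange in Eq. (1) has two-spin energies $J_z/4$ (twice) and $-J_z/4\pm J_\perp/2$. For $J_z\le0$, the impurity is screened exactly when the lowest of these levels is nondegenerate.

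## III. Positivity of the imaginary-time evolution

### A. Two-copy representation

We quantize all spins along $y$. Up to the sign of axis 2, we label the axes $(1,2,3)=(x,z,y)$ in case (a) and $(1,2,3)=(z,x,y)$ in case (b). In both cases $J_1<0$ and $|J_2|\le|J_1|$. We write $\sigma^a=2S^a$ and $\sigma^\pm=(\sigma^1\pm i\sigma^2)/2$.

Order the bath modes on a line as $L\!\uparrow,\dots,1\!\uparrow,1\!\downarrow,\dots,L\!\downarrow$. All fermion bilinears in $H$ then join neighbors, so a Jordan–Wigner transformation produces no signs. We exchange particles and holes on the $\downarrow$ half, and convert each half back to fermions $a_l$ with strings starting at site 1. For a field along axis 3 this gives

$$
H=K\otimes1+1\otimes K-\tfrac h2\sigma^3
-g_+(\sigma^+a_1^\dagger\otimes a_1^\dagger+{\rm h.c.})
-g_-(\sigma^+a_1\otimes a_1+{\rm h.c.}), \tag{2}
$$

$$
K=-\sum_lt_l(a_l^\dagger a_{l+1}+{\rm h.c.})+\tfrac{J_3}4\sigma^3(n_1-\tfrac12),
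\qquad g_\pm=\tfrac14(|J_1|\pm J_2).
$$

Up to a sign, $a_l^\dagger\otimes a_m^\dagger$ is the original operator $c^\dagger_{l\uparrow}c_{m\downarrow}$.

In case (a), both $g_\pm$ are positive. Their product is proportional to $J_\perp^2-J_z^2$, the invariant of the scaling equations [1]. In case (b), $g_->0$ and $g_+\ge0$.

Call an operator *nonnegative* if its matrix elements in the basis of $\sigma^3$ and occupation numbers are nonnegative. The off-diagonal part of $-H$ is nonnegative, and hence so is $e^{-tH}$. Its elementary *moves* are hops and *kinks*, the latter being the terms with $g_\pm$.

Expanding in kinks gives

$$
Z=\int d\gamma\,w(\gamma)^2,\qquad w(\gamma)\ge0. \tag{3}
$$

A history $\gamma$ is a trajectory $\sigma(t)=\pm1$, together with a choice of $a_1$ or $a_1^\dagger$ at each flip. The positive measure $d\gamma$ contains the factors $g_\pm$ and the field. The amplitude $w(\gamma)$ is the trace over one copy, evolved with $K$ and with the chosen operators inserted.

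An extra insertion of $\sigma^1$ creates a *bare flip*, which carries no fermion operator. An insertion of $A\otimes A$ replaces $w^2$ by the square of the one-copy trace with $A$ inserted.

For $w(\gamma)>0$, let $\langle\cdot\rangle_\gamma$ be the normalized one-copy average. Since $w$ is a determinant of free propagators, Sylvester's determinant identity shows that this average obeys Wick's theorem. Appendix A proves the following.

**Lemma 1.** *Let $N_l=n_1+\dots+n_l$. Then ${\rm Cov}_\gamma\big(n_1(r),N_l(t)\big)\ge0$ for all $l,r,t$.*

### B. Ground states of the infinite chain

Consider any sequence with $L,\beta\to\infty$ and $h\to0$, the field lying along axis 3. A subsequence of the Gibbs states converges to a ground state of the infinite chain [15].

In the Hilbert space of this state, let $\Omega$ be the cyclic vector and $H\ge0$ the Hamiltonian, with $H\Omega=0$. Time-ordered imaginary-time correlations converge locally uniformly to those of $\Omega$. Indeed, they are bounded analytic functions whose real-time boundary values converge.

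Let $P$ project onto $\ker H$, and set $\Sigma^a=P\sigma^aP$. These operators describe the residual spin.

A *word* is a product of factors $\sigma^1$, $(1\pm\sigma^3)/2$ and $e^{-tH}$. Let $\mathcal C$ be the closed convex cone generated by words acting on $\Omega$. It is invariant under $P=\lim_{t\to\infty}e^{-tH}$, under $\Sigma^1$, and under $P\pm\Sigma^3$. By Bernstein approximation, $P\mathcal C$ is also invariant under $F(\Sigma^3)$ for continuous $F\ge0$. We denote the closed span of $P\mathcal C$ by $\mathcal G$. It contains $\Omega$.

The next lemma, also proved in Appendix A, concerns operators that conserve the total number of atoms.

**Lemma 2.** *Let $\Xi_\pm\in\ker H$ satisfy $\langle\Xi_+|Ae^{-sH}B|\Xi_-\rangle\ge0$ for all nonnegative local $A,B$ and all $s\ge0$. Set $\Lambda(A)=\langle\Xi_+|A|\Xi_-\rangle$. Let $\eta,\eta'$ be configurations of the impurity and an initial block of sites. Whether $\Lambda(|\eta\rangle\langle\eta'|)$ vanishes is unchanged by a move inside the block applied to $\eta$ or to $\eta'$.*

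The hypothesis holds for $\Xi_\pm\in P\mathcal C$. It also holds for limits of nonnegative finite-volume ground states.

### C. Green's functions of the bath

Let $\Psi$ be a ground state of a finite or infinite chain, with its energy set to zero. Fix a spin species, quantized along $z$.

The vectors $e_l=(c_l^\dagger\Psi,\overline{c_l\Psi})$ are orthonormal. The Green's function is

$$
G_{lm}(i\omega)=\langle e_l,(i\omega-\mathcal L)^{-1}e_m\rangle,\qquad \mathcal L=H\oplus(-\overline H).
$$

For $l\ge2$, $\mathcal Le_l$ is given by the free one-particle Hamiltonian. Let $\phi_l$ be the square-summable solution of the free equation on $l\ge2$, normalized by $\phi_1=1$. Let $G^D$ be the free resolvent with site 1 removed. Then $G_{l1}=G_{1l}=\phi_lG_{11}$, and for $\omega>0$,

$$
G_{ll}=G^D_{ll}+\phi_l^2G_{11}\quad(l\ge2),\qquad
\omega|G_{11}|^2\sum_l|\phi_l|^2\le|{\rm Im}\,G_{11}|. \tag{4}
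$$

The second relation is Bessel's inequality for $(i\omega-\mathcal L)^{-1}e_1$. Finally,

$$
\langle n_l\rangle-\tfrac12=\frac1\pi\int_0^\infty{\rm Re}\,G_{ll}(i\omega)\,d\omega, \tag{5}
$$

up to a term no larger than half the spectral weight at zero energy. These formulas also hold with a spin-dependent potential on the chain.

## IV. Screening in the easy-plane regime

### A. Absence of a residual spin

Part (a) follows from two statements. The first excludes a residual spin that can be flipped coherently. The second, proved in Appendix C, excludes a classical one.

**Proposition 1.** *If $g_+,g_->0$, then $\Sigma^1$ and $\Sigma^3$ commute on $\mathcal G$.*

**Proposition 2.** *The operator $P(S^x+iS^y)P$ is nilpotent.*

In case (a), the restriction of $\Sigma^1+i\Sigma^3$ to $\mathcal G$ is therefore both normal and nilpotent. Hence it vanishes, and $\Sigma^3\Omega=0$. This gives $\langle S^y\rangle\to0$ along every sequence of Sec. III B.

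Now suppose that $C^y(\tau)\ge c>0$ along some sequence with $\tau,L\to\infty$ and $\beta\ge2\tau$. By monotonicity, a limit state would satisfy $\langle\Omega|\sigma^3e^{-\tau H}\sigma^3|\Omega\rangle\ge4c$ for all $\tau$. That would mean $\|\Sigma^3\Omega\|^2\ge4c$, which is impossible.

The matrix elements of $\sigma^1$ are the moduli of those of $\sigma^2$. Thus $C^z\le C^x=C^y$, and all three correlations decay. The Curie constant vanishes because $\chi^a/\beta\le C^a(\tau)+\tau/(2\beta)$.

The same domination, combined with rotations about $z$, shows that the free energy obeys $\mathcal F(\mathbf h)\ge\mathcal F(|\mathbf h|\hat y)$. Concavity then gives

$$
\langle\mathbf h\cdot\mathbf S\rangle_{\mathbf h}\le\mathcal F(0)-\mathcal F(2\mathbf h)\le2|\mathbf h|\,\langle S^y\rangle_{2|\mathbf h|\hat y}.
$$

This proves part (a), given the two propositions.

### B. Response of the bath to a flip

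Suppose that Proposition 1 fails. Then $\Sigma^1$ fails to commute on $\mathcal G$ with the spectral projection of $\Sigma^3$ above some $\theta$, which we may take not to be an eigenvalue.

Applying nonnegative functions of $\Sigma^3$ to vectors in $P\mathcal C$, we obtain unit vectors $\Xi_\pm\in P\mathcal C$ with two properties. Their $\Sigma^3$-spectra lie strictly above and strictly below $\theta$, respectively, and

$$
\Lambda(\sigma^1)=\langle\Xi_+|\sigma^1|\Xi_-\rangle>0.
$$

A single bare flip can thus change the long-time average of $\sigma(t)$. Appendix B constructs the particle and hole propagators $u_l(s)$ and $v_l(s)$ that emanate from such a flip. We write $a(f)=\sum_lf_la_l$, and use $C$ for finite constants.

**Lemma 3.** *There are Lipschitz functions $u_l,v_l$ ($l\ge2$) from $\mathbb R$ to a real Hilbert space, and continuous functions $\Phi_l\ge0$ ($l\ge1$), with the following properties.*

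1. *For $l\ge3$, $\partial_su_l=u_{l+1}+u_{l-1}$ and $\partial_sv_l=-v_{l+1}-v_{l-1}$.*
2. *For real, finitely supported $f$ with $f_1=0$,*
$$
\int\Big\|\sum_lf_lu_l\Big\|^2ds\le C\Lambda\big(a(f)\otimes a(f)\big),\qquad
\int\Big\|\sum_lf_lv_l\Big\|^2ds\le C\Lambda\big(a(f)^\dagger\otimes a(f)^\dagger\big).
$$
3. *$\Phi_l-\Phi_{l-1}=\langle u_l,v_l\rangle$ for $l\ge2$, and $\partial_s\Phi_2=\langle u_3,v_2\rangle-\langle u_2,v_3\rangle$.*
4. *$\Phi_1$ is integrable, and $\Phi_1(0)>0$.*

### C. Ward identity

We now show that these properties are incompatible. Define

$$
\zeta(\omega)=\tfrac12\,{\rm sgn}(\omega)\big(\sqrt{\omega^2+4}-|\omega|\big).
$$

It satisfies $1/\zeta-\zeta=\omega$, and $\zeta'=-\zeta^2/(1+\zeta^2)$ away from $\omega=0$.

By property 2, the $L^2$ norms of $u_l$ and $v_l$ are bounded uniformly in $l$. This excludes the growing solution of property 1. With the convention $\hat u(\omega)=\int e^{-i\omega s}u(s)\,ds$, we find

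$$
\hat u_l=(-i\zeta)^{l-2}\,U(\omega),\qquad \hat v_l=(i\zeta)^{l-2}\,V(\omega),\qquad U,V\in L^2.
$$

*Low frequencies.* Take the normalized wave packet with $f_{2j}=(-1)^j/\sqrt\ell$ for $1\le j\le\ell$, and $f_l=0$ otherwise. Set $X_\ell=a(f)\otimes a(f)$.

This operator has norm one and commutes with $\sigma^3$ and with the kinks. Hopping acts on $f$ only at the two ends of the packet, so $\|[H,X_\ell]\|=O(\ell^{-1/2})$. Every weak limit point of $X_\ell$ therefore commutes with $P$ and $\sigma^3$, and hence with $\Sigma^3$. Such an operator cannot connect $\Xi_-$ to $\Xi_+$. It follows that $\Lambda(X_\ell)\to0$, and likewise $\Lambda(X_\ell^\dagger)\to0$.

For $|\omega|\le1/\ell$,

$$
\Big|\sum_lf_l(\mp i\zeta)^{l-2}\Big|=\ell^{-1/2}\sum_{j=0}^{\ell-1}\zeta^{2j}\ge\sqrt\ell/e.
$$

Property 2 now yields

$$
\ell\int_{|\omega|\le1/\ell}\big(\|U\|^2+\|V\|^2\big)\,d\omega\longrightarrow0. \tag{6}
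$$

*Particle conservation.* Let $A_l=\int\Phi_l\,ds\ge0$, and let $p(\omega)=\langle U(\omega),V(\omega)\rangle/2\pi$, an integrable function. Property 3 gives

$$
A_l-A_{l-1}=\int(-\zeta^2)^{l-2}p\,d\omega,
$$

$$
\hat\Phi_2(\nu)=\int\frac{d\omega}{2\pi}\,\langle U(\omega),V(\omega+\nu)\rangle\,\frac{\zeta(\omega)-\zeta(\omega+\nu)}{\nu}.
$$

Let $\nu=1/\ell\to0$. The window $-\nu<\omega<0$ straddles the jump of $\zeta$, and its contribution vanishes by Eq. (6) and the Cauchy–Schwarz inequality. Elsewhere the quotient is bounded and tends to $\zeta^2/(1+\zeta^2)$. Hence $A_2=\int\zeta^2p/(1+\zeta^2)\,d\omega$, and the recursion gives

$$
A_l=-\int\frac{(-\zeta^2)^{l-1}}{1+\zeta^2}\,p\,d\omega\qquad(l\ge1). \tag{7}
$$

*Positivity.* Equation (7) is a pure Friedel oscillation, yet every $A_l$ is nonnegative. For each $n$,

$$
A_1\le\sum_{j=0}^n\binom njA_{j+1}=-\int\frac{(1-\zeta^2)^n}{1+\zeta^2}\,p\,d\omega.
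$$

The right-hand side tends to zero by dominated convergence. Thus $A_1=0$, which contradicts $\Phi_1(0)>0$. This proves Proposition 1. ∎

## V. Local moment in the easy-axis regime

We turn to part (b), with $L$ odd and $h=0$. Axis 1 is now $z$. We show that a ground state carries more spin than the distant part of the chain can hold.

### A. Spin of the finite chain

The following is an anisotropic version of the level ordering of Ref. [9].

Let $N,N'$ be the particle numbers of the two copies. Their difference $d$ is conserved. Resolving $w=\sum_Nw_N$ by the particle number at time zero gives

$$
Z_d=\int d\gamma\sum_Nw_Nw_{N-d}\le Z_0.
$$

The ground-state energy is therefore attained at $d=0$, where the bath contains $L$ atoms.

Let $\mathcal R$ exchange the $\uparrow$ and $\downarrow$ modes of the bath. The operator $\sigma^1\mathcal R$ is the parity of the number of spins pointing along $-z$. It therefore equals $(-1)^{(L+1)/2-S^z_{\rm tot}}$.

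On the other hand, $\mathcal R$ reverses the Jordan–Wigner order, so it is $(-1)^{(L-1)/2}$ times a permutation matrix. Hence $-(-1)^{S^z_{\rm tot}}$ is a permutation matrix.

By the Perron–Frobenius theorem there is a nonnegative ground state. Adding its image under this permutation gives a nonzero vector, so some ground state has odd $S^z_{\rm tot}=q$.

For $g_+>0$, the sector $d=0$ consists of two irreducible blocks, labeled by $\Pi=\sigma^3(-1)^N$. Each block has a unique lowest state, which is positive. The real operator $S^z_{\rm tot}$ anticommutes with $\Pi$. These two states are therefore degenerate, and their sum has $S^z_{\rm tot}=\pm q$. The case $g_+=0$ follows by a limit at fixed $L$.

In all cases, there is a nonnegative normalized ground state $\Psi_L$ with

$$
|\langle S^z_{\rm tot}\rangle|\ge1. \tag{8}
$$

### B. Local magnetization

Let $Q^{(k)}=S^z+\sum_{l\le k}s_l^z$. Appendix D shows that, for each spin species,

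$$
\limsup_{k\to\infty}\,\limsup_{L\to\infty}\Big|\sum_{l>k}\big(\langle n_l\rangle-\tfrac12\big)\Big|
\le\frac{1+\ln2}{2\pi}+\frac{\ln3}2<0.82. \tag{9}
$$

By Eq. (8), every limit state $\Lambda$ of the $\Psi_L$ has $|\Lambda(Q^{(k)})|\ge0.18$ for large $k$.

Suppose that $\Lambda(S^z)=0$. Then $\Lambda(|\bar\eta\rangle\langle\eta|)=0$ for all $\eta$, where the bar reverses the impurity spin.

The operator $s_l^z$ is a combination of terms $|\eta\rangle\langle\eta'|$ in which one configuration has an extra particle in each copy. Hops and one $g_-$ kink turn such a pair into one that differs only in the impurity spin. The kink is applied to the fuller configuration if $\sigma^3=-1$, and to the emptier one if $\sigma^3=+1$.

Lemma 2 then gives $\Lambda(s_l^z)=0$ for all $l$, which contradicts $\Lambda(Q^{(k)})\neq0$.

Since $S^z$ and $\Psi_L$ are nonnegative, we conclude that $\liminf_L\langle\Psi_L|S^z|\Psi_L\rangle>0$. By the variational principle, a positive field can only increase this magnetization. This proves part (b). ∎

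## VI. Outlook

On the half-filled chain, a drive that takes ferromagnetic couplings across the isotropic line induces a true quantum phase transition. This holds however strong the couplings are, including the regime where second-order scaling is uncontrolled.

Several questions remain open. We have not proved that the susceptibility is finite, and our argument gives no estimate of the Kondo temperature. We have not treated the antiferromagnetic wedge $J_z\ge|J_\perp|$. The proof uses particle–hole symmetry and a uniform one-dimensional bath, so the potential scattering generated by the drive must be compensated. Finally, the theorem concerns the effective Hamiltonian (1), and does not control Floquet heating.

## Appendix A: Proofs of Lemmas 1 and 2

*Lemma 1.* Define heights $H_l(t)$, for $0\le l\le L$, as $N_l(t)$ minus the net number of particles inserted by $\gamma$ up to time $t$. Here $N_0=0$. The height $H_0$ is fixed by $\gamma$, and an insertion leaves all other heights unchanged.

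Trotterize the evolution into the potential factor and the factors $1+\delta\,t_l(a_l^\dagger a_{l+1}+{\rm h.c.})$. The weight of a height configuration is then a product of two kinds of terms:

- functions of $H_l-H_{l-1}$, supported in $\{0,1\}$;
- functions of the change of one height in one step, equal to $(\delta t_l,1,\delta t_l)$ on $\{-1,0,1\}$ for the active bond, and supported on $\{0\}$ otherwise.

For small $\delta$, each term is a log-concave function of a height difference. The weight $W$ therefore satisfies $W(H\vee H')W(H\wedge H')\ge W(H)W(H')$. Under this condition, increasing functions are nonnegatively correlated [13]. Both $n_1(r)$ and $N_l(t)$ are increasing, and the limit $\delta\to0$ proves the lemma. ∎

*Lemma 2.* Let $A=|\eta\rangle\langle\eta'|$ with $\Lambda(A)=0$. Let $B$ project onto a configuration $\eta''$ that is one move away from $\eta'$. Both $B$ and $1-B$ are nonnegative, so

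$$
0\le\langle\Xi_+|Ae^{-sH}B|\Xi_-\rangle\le\langle\Xi_+|Ae^{-sH}|\Xi_-\rangle=0.
$$

Differentiating at $s=0$ gives $\Lambda(A[H,B])=0$. Since $AB=0$, the operator $-A[H,B]$ is a sum of nonnegative terms. One of them is a positive multiple of $|\eta\rangle\langle\eta''|$, so $\Lambda$ vanishes on it. Moves are reversible, and the argument for $\eta$ is the same. ∎

## Appendix B: Construction of the propagators

*Local fluctuations.* Let $D$ project onto the configurations in which the two copies have different occupations at site 1. We claim that

$$
2c_0:=\Lambda(\sigma^1D)>0.
$$

Since $\Lambda(\sigma^1)>0$, some configuration $\eta$ on two sites has $\Lambda(|\bar\eta\rangle\langle\eta|)>0$. If $\eta$ is not in the range of $D$, one hop brings it there, unless all four occupation numbers agree. In that case a kink followed by a hop does so. Because $g_\pm>0$, the same moves can be applied to $\bar\eta$. Lemma 2 proves the claim.

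*The ensemble.* Fix $T$, and approximate $\Xi_\pm$ by $W_\pm\Omega$, where $W_\pm$ are nonnegative combinations of words. In the finite thermal trace, insert $W_-$ before time $-3T$ and $W_+^\dagger$ after time $3T$. Insert also a bare flip at a time $r$, averaged uniformly over $[-T,T]$.

The kink expansion defines a positive measure $\mu$ on pairs $(r,\gamma)$. At fixed $T$, we first take the limit of Sec. III B and then let $W_\pm\Omega\to\Xi_\pm$. The estimates below hold up to errors that vanish in this limit.

Let $E$ be the event that both of the following hold:

- $\int_r^{r+s}(\sigma(t)-\theta)\,dt>0$ whenever $R\le|s|\le2T$;
- the trajectory has at most $M$ flips in $[r-R,r+R]$.

The first condition cannot hold at two times in $[-T,T]$ that are at least $R$ apart. Hence **each trajectory has at most $M$ flips in $[-T,T]$ at which $E$ holds.**

We next choose $R$ and $M$, independently of $T$, so that $\mu(E^c)\le c_0/2$.

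Consider failure of the first condition for $s>0$. Apply the Cauchy–Schwarz inequality to the trace, reflecting time about $r$. This bounds the weight of failure by the square root of its weight in the ensemble with $W_+$ at both ends and no flip inserted at $r$.

In the limit, that ensemble is a stationary process. By Birkhoff's theorem, its time average converges almost surely. Since $e^{-tH}\to P$, the moments of the limit are $\langle\Xi_+|(\Sigma^3)^n|\Xi_+\rangle$. The limit therefore exceeds $\theta$ almost surely, and the weight of failure tends to zero as $R\to\infty$, uniformly in $T$. The case $s<0$ is the same, with $\Xi_-$ in place of $\Xi_+$.

Finally, the integral against $\mu$ of the number of kinks in $[r-R,r+R]$ is at most $4R(g_++g_-)$. Markov's inequality then fixes $M$.

*The propagators.* For $|s|\le T$ and $l\ge1$, define

$$
u_l(s)=\langle\mathcal T a_l(r+s)a_1^\dagger(r)\rangle_\gamma,\qquad
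v_l(s)=\langle\mathcal T a_l^\dagger(r+s)a_1(r)\rangle_\gamma,
$$

where $\mathcal T$ is fermionic time ordering. We regard these as vectors in $L^2(E,\mu)$.

Wick's theorem gives ${\rm Cov}_\gamma(n_1(r),n_l(r+s))=u_l(s)v_l(s)$. By Lemma 1,

$$
\Phi_l(s):=\sum_{m\le l}\langle u_m(s),v_m(s)\rangle=\int_Ed\mu\;{\rm Cov}_\gamma\big(n_1(r),N_l(r+s)\big)\ge0.
$$

For $l\ge2$, the operator $a_l$ anticommutes with all inserted fermions. Hence

$$
\partial_su_l=t_lu_{l+1}+t_{l-1}u_{l-1},
$$

and $v_l$ obeys the same equation with the opposite sign.

At a kink, $N_l$ jumps by a deterministic amount, which does not affect the covariance. The continuity equation therefore gives, for all $l\ge1$,

$$
\partial_s\Phi_l=t_l\big(\langle u_{l+1},v_l\rangle-\langle u_l,v_{l+1}\rangle\big).
$$

At $s=0$, write $\bar n=\langle n_1(r)\rangle_\gamma$. Then $\int d\mu\,\bar n(1-\bar n)=c_0$, so

$$
\Phi_1(0)\ge c_0-\mu(E^c)\ge c_0/2.
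$$

*Bounds.* The norm $\|u_l(s)\|^2$ is at most the correlation of $\sigma^1a_1^\dagger\otimes a_1^\dagger$ at time $r$ with $a_l\otimes a_l$ at time $r+s$. It is therefore at most one. The same bound holds for $v_l$.

For the integrated bound, note that $w(\gamma)\sum_lf_lu_l(s)$ is, up to a sign, the amplitude of another history. In that history, the bare flip has become a kink inserting $a_1^\dagger$, and $a(f)$ is inserted at time $r+s$.

The conversion multiplies the measure by $g_+$ or $g_-$. Each resulting history arises from at most $M$ values of $r$. All other histories with $a(f)\otimes a(f)$ inserted contribute squares, which are nonnegative. Since $r+s\in[-2T,2T]$, we obtain

$$
\int_{-T}^T\Big\|\sum_lf_lu_l(s)\Big\|^2ds\le\frac{2M}{\min(g_+,g_-)}\,\Lambda\big(a(f)\otimes a(f)\big). \tag{B1}
$$

The same argument applies to $v$, with adjoint operators. Taking $f$ supported on site 1 shows that $\int\Phi_1\,ds$ is bounded uniformly in $T$.

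*The limit.* Let $T\to\infty$ along a diagonal sequence. The pointwise bounds and the equations of motion make the $\Phi_l$ uniformly Lipschitz. They do the same for all inner products among the $u_l(s)$ and $v_m(s')$ with $l,m\ge2$.

A subsequence therefore converges locally uniformly. The limiting inner products form a positive semidefinite kernel, which is realized by vectors in a Hilbert space. The equations of motion pass to the limit in integrated form, and Eq. (B1) does so by Fatou's lemma. This proves Lemma 3. ∎

## Appendix C: Bound on the residual spin

We prove Proposition 2 by constructing a bounded generator of $z$ rotations on $\ker H$.

*Displaced spin.* We first show that every infinite-volume ground state of $H-\epsilon Q^{(k)}$, with $|\epsilon|$ small, satisfies

$$
|\langle Q^{(k)}\rangle|\le C(1+|\epsilon|k). \tag{C1}
$$

Each species sees a potential $\mp\epsilon/2$ on the sites $l\le k$. Let $\lambda$ and $\lambda'$ be the roots inside the unit disk of

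$$
\lambda+1/\lambda=-i\omega,\qquad \lambda'+1/\lambda'=-(i\omega\pm\epsilon/2).
$$

Both are $O(1/(1+\omega))$. Both $1-\lambda\lambda'$ and $1-\lambda'^2$ stay bounded away from zero.

Matching at the potential step gives $\phi_l\propto\lambda'^{\,l}(1+\rho\lambda'^{\,2(k-l)})$ for $2\le l\le k$, where

$$
\rho=\frac{\lambda'(\lambda-\lambda')}{1-\lambda\lambda'}=O(|\epsilon||\lambda|^3).
$$

Beyond the step, $\phi_{l+1}=\lambda\phi_l$. For $\omega\le1$, both $1-|\lambda|$ and $1-|\lambda'|$ are $O(\omega)$, so $\sum_l|\phi_l|^2\ge c/\omega$. Equation (4) then gives $|G_{11}|\le C$ for all $\omega$. In particular, there is no spectral weight at zero energy.

Let $g=1/(\lambda'-1/\lambda')$ be the local Green's function of the uniform chain. For $2\le l\le k$, Eq. (4) becomes

$$
G_{ll}=g+\lambda'^{\,2(l-1)}(t_1^2G_{11}-g)+O\big(|\epsilon|/(1+\omega^2)\big).
$$

Insert this in Eq. (5). The first and last terms contribute $O(\epsilon)$ per site. The geometric sum of the middle term over $l$ is $O(1/(1+\omega^2))$, so it contributes $O(1)$ in total. This proves Eq. (C1).

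*An operator inequality.* Take $\epsilon=\pm1/\ell$ and $k\le\ell$. Choose unit vectors in spectral subspaces that shrink to the bottom of the spectrum of $H-\epsilon Q^{(k)}$. Any limit point of the corresponding states is a ground state of the perturbed dynamics.

Since $H\ge0$, Eq. (C1) shows that the bottom of the spectrum is at least $-C|\epsilon|$. Averaging over $k$, we obtain

$$
\pm Q_\ell\le\ell H+C,\qquad Q_\ell=\frac1\ell\sum_{k=1}^\ell Q^{(k)}. \tag{C2}
$$

*A bounded generator.* Only hopping contributes to $[Q_\ell,[H,Q_\ell]]$, which has norm $O(1/\ell)$. For a unit vector $\Xi\in\ker H$, this gives $\langle Q_\ell\Xi|H|Q_\ell\Xi\rangle\le C/\ell$.

Equation (C2) and the Cauchy–Schwarz inequality now imply

$$
\|Q_\ell\Xi\|^2\le\langle Q_\ell\Xi|\ell H+C|Q_\ell\Xi\rangle^{1/2}\,C^{1/2}\le C'\big(1+\|Q_\ell\Xi\|^2\big)^{1/2}.
$$

The vectors $Q_\ell\Xi$ are thus uniformly bounded, and their energy tends to zero. Hence $(1-P)Q_\ell\Xi\to0$ weakly.

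Let $Q$ be a weak limit point of $PQ_\ell P$, and set $Y=P(S^x+iS^y)P$. The identity $[Q_\ell,S^x+iS^y]=S^x+iS^y$ gives $[Q,Y]=Y$ in the limit. It follows that $n\|Y^n\|\le2\|Q\|\,\|Y^n\|$, so $Y^n=0$ for large $n$. ∎

## Appendix D: Spin in the distant part of the chain

Let $L$ be odd, and write $\omega=2\sinh\kappa$. The chain without site 1 is bipartite and has no zero mode, so ${\rm Re}\,G^D_{ll}=0$. The free equation gives, for $l\ge2$,

$$
\phi_l^2=t_1^2\,\frac{1-(-1)^l\cosh2\kappa(L+1-l)}{2\cosh^2\kappa L}.
$$

Bounding the alternating sum by its first term, we find

$$
\sum_{l>k}\phi_l^2=t_1^2\Big(1-\frac kL\Big)b(\omega)+O(e^{-2\kappa k}),\qquad b(\omega)=\frac L{2\cosh^2\kappa L}.
$$

Also, $\omega\sum_{l\ge2}|\phi_l|^2=t_1^2y$, where $y=\sinh\kappa(L-1)/\cosh\kappa L$. Equation (4) therefore confines $G=t_1^2G_{11}$ to a disk, in which

$$
|{\rm Im}\,G|\le1/y,\qquad|{\rm Re}\,G|\le1/(2y). \tag{D1}
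$$

Write $G(i\omega)=\int d\varrho(\varepsilon)/(i\omega-\varepsilon)$. An atom at $\varepsilon=0$ obeys the estimates below, read as the limit $\varepsilon\to0$.

*The oscillating part.* Equation (D1) implies $\varrho([-\delta,\delta])\le C\delta$ for $1/L\le\delta\le1$. For large $L$, it follows that

$$
\int_0^\delta|{\rm Re}\,G|\,d\omega\le\int\arctan(\delta/|\varepsilon|)\,d\varrho\le C\sqrt\delta.
$$

For $\omega>\delta$, we use $|G|\le t_1^2/\omega$. The term $O(e^{-2\kappa k})$ therefore drops out of Eq. (5) as $L\to\infty$ and then $k\to\infty$.

*The smooth part.* It remains to bound $\pi^{-1}\int_0^\infty b\,{\rm Re}\,G\,d\omega$. At fixed $\xi=\kappa L$, as $L\to\infty$, we have $y\to\tanh\xi$ and $b\,d\omega\to dy$. We split the integral at the frequency $\omega_0$ where $\xi=\xi_0=\frac12\ln3$, so that $y\to1/2$.

Above $\omega_0$, Eq. (D1) bounds the contribution by

$$
\frac1\pi\int_{1/2}^1\frac{dy}{2y}=\frac{\ln2}{2\pi}.
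$$

Below $\omega_0$, replacing ${\rm Re}\,G(i\omega)$ by ${\rm Re}\,G(i\omega_0)$ gives at most $1/(2\pi)$. To bound the error of this replacement, we use

$$
\Big|\frac{\varepsilon}{\omega^2+\varepsilon^2}-\frac{\varepsilon}{\omega_0^2+\varepsilon^2}\Big|
\le\frac{|\varepsilon|}{\omega^2+\varepsilon^2}\,\frac{\omega_0^2}{\omega_0^2+\varepsilon^2}.
$$

Since $b\le L/2$, the error is at most $\frac14L\,\omega_0\,|{\rm Im}\,G(i\omega_0)|$. By Eq. (D1), this is at most $\xi_0$ in the limit. The three contributions add up to Eq. (9). ∎
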